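# On the Hom-form of Grothendieck's birational anabelian conjecture for geometrically pro-Σ Galois groups in characteristic p > 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an open homomorphism between geometrically pro-Σ Galois groups of global function fields of characteristic $p$ comes from a field embedding as soon as it maps almost every decomposition group into a decomposition group. Here Σ is any nonempty set of primes different from $p$. No properness or inertia-rigidity is assumed.

**Contents**

- §0. Introduction
- §1. Generalities on unit roots of lisse sheaves
- §2. Local properties of homomorphisms between Galois groups
- §3. Recovering tame characters
- §4. Recovering rational functions
- §5. Recovering the field embedding

## §0. Introduction

For $i=1,2$, let $K_i$ be the function field of a proper, smooth, geometrically connected curve over a finite field $k_i$ of characteristic $p$. Fix closures $K_i^{\rm sep}\subset\overline K_i$. We identify the algebraic closures of $\mathbb F_p$ in $\overline K_1$ and $\overline K_2$ with one field $\mathbb F$.

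Let $\tilde K_i\subset K_i^{\rm sep}$ be a Galois extension of $K_i$ containing $\mathbb F$, with group $\mathfrak G_i$. There is an exact sequence
$$1\to\overline{\mathfrak G}_i\to\mathfrak G_i\to G_{k_i}\to1 .$$
If $\tilde K_i$ is the maximal pro-Σ extension of $K_i\mathbb F$, for a set of primes Σ, we write $G_i^{(\Sigma)}$ for $\mathfrak G_i$. For these groups, the analogue of Grothendieck's conjecture reads as follows.

**Hom-form.** Each open homomorphism $G_1^{(\Sigma)}\to G_2^{(\Sigma)}$ is induced by a separable embedding $K_2\hookrightarrow K_1$.

Isomorphisms were treated by Uchida [Uchida] when Σ contains all primes (the profinite case). Saïdi and Tamagawa treated them when Σ omits only $p$ (the prime-to-characteristic case) [ST1], and for certain large infinite sets Σ [ST3]. See [MG] for recent work on isomorphisms between metabelian quotients of fundamental groups. For number fields, the Hom-form for solvably closed extensions is proved in [OpenAI].

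The closest earlier result on homomorphisms of function field Galois groups is the following.

**Theorem (Saïdi, Tamagawa [ST2, Theorem B]).** *In the profinite and the prime-to-characteristic cases, an open homomorphism which is proper and inertia-rigid is induced by a unique separable embedding.*

Properness consists of two conditions. The homomorphism must be *well-behaved*, meaning that it maps every decomposition group onto an open subgroup of a decomposition group. The resulting map on places must also have finite fibers. Inertia-rigidity requires the maps on tame inertia groups to be positive integer multiples of a single isomorphism. It is left open in [ST2] whether this last condition is automatic. Well-behaved homomorphisms of fundamental groups are studied in [CV].

We remove finiteness of fibers and inertia-rigidity, weaken the other two hypotheses, and allow much smaller Galois groups. Let $\sigma:\mathfrak G_1\to\mathfrak G_2$ be a continuous homomorphism.

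- We say that $\sigma$ *respects constants* if $\sigma(\overline{\mathfrak G}_1)\subset\overline{\mathfrak G}_2$ and the induced map $G_{k_1}\to G_{k_2}$ is open.
- A place $x$ of $K_1$ is *good* if $\sigma$ maps a decomposition group at $x$ into a decomposition group. Otherwise it is *bad*.
- We call $\sigma$ *point-theoretic* if only finitely many places are bad.
- We call $\sigma$ *degenerate* if its whole image lies in one decomposition group.

A field is *$\ell$-closed* if it has no cyclic extension of degree $\ell$. Our main result is the following.

**Theorem A.** *Assume that $\tilde K_2$ is $\ell$-closed for one prime $\ell\ne p$. Let $\sigma:\mathfrak G_1\to\mathfrak G_2$ be point-theoretic and respect constants. Then either $\sigma$ is degenerate, or there is a unique field embedding $\tilde\gamma:\tilde K_2\to\tilde K_1$ such that*
$$\tilde\gamma\circ\sigma(g)=g\circ\tilde\gamma\qquad(g\in\mathfrak G_1)$$
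*and $K_1/\tilde\gamma(K_2)$ is separable.*

**Theorem B.** *Let Σ be any nonempty set of primes not containing $p$. Then the natural map*
$$\operatorname{Hom}(K_2,K_1)^{\rm sep}\longrightarrow\operatorname{Hom}(G_1^{(\Sigma)},G_2^{(\Sigma)})^{\rm pt}/\operatorname{Inn}(G_2^{(\Sigma)})$$
*is bijective, where "pt" denotes the open point-theoretic homomorphisms. In particular, an open homomorphism is induced by a field embedding if and only if its kernel contains the inertia groups of only finitely many places.*

Theorem B applies to every isomorphism, so it answers Question 2 of [ST3] for fields of the same characteristic. In the two cases of [ST2], Theorem A shows that a nondegenerate well-behaved homomorphism is automatically open, proper and inertia-rigid (Corollary 5.3).

Finiteness of fibers holds without any assumption on the number of bad places.

**Theorem C.** *Assume that $\tilde K_2$ is $\ell$-closed for one prime $\ell\neq p$, and that $\sigma$ respects constants and is nondegenerate. For each place $y$ of $K_2$, only finitely many places of $K_1$ have a decomposition group mapped into a decomposition group at $y$.*

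We do not prove that every open homomorphism is point-theoretic. By Theorem B, this statement about decomposition groups is equivalent to the pro-Σ Hom-form.

The method is as follows. Kummer theory, which is used in [ST2], sees only the $\ell$-primary parts of the values of functions when $\Sigma=\{\ell\}$. We construct hypergeometric sheaves with pro-$\ell$ monodromy whose $p$-adic unit root, reduced modulo $p$, is a full Kummer character. We pull these sheaves back along $\sigma$ and apply Abe's theorem on crystalline companions. This produces tame characters of $G_{K_1}$ which need not factor through $\mathfrak G_1$. Their reciprocity laws yield linear relations among multiplicative functions, and finite differences show that these functions are products of field embeddings.

Pulling back geometric Galois representations along an abstract homomorphism is an idea found in [Stix]. The use of $p$-adic digits of tame characters in anabelian geometry goes back to [Tamagawa].

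In §1 we construct the sheaves. In §2 we prove Theorem C. In §3 we transfer tame characters from $K_2$ to $K_1$, and in §4 we transfer individual functions. In §5 we prove Theorems A and B.

## §1. Generalities on unit roots of lisse sheaves

### 1.1. Unit roots

Fix a prime $\ell\ne p$ and an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$. Fix also a place $\mathfrak p$ of $\overline{\mathbb Q}$ above $p$, and identify its residue field with $\mathbb F$. Let $\omega:\mathbb F^\times\to\overline{\mathbb Q}^\times$ be the Teichmüller character, with $\omega(0)=0$.

Frobenius elements are geometric. A *unit root* is an algebraic Frobenius eigenvalue which is a $\mathfrak p$-adic unit. Unit roots are counted with multiplicity.

**Theorem 1.1** (Lafforgue, Abe, Katz, Crew). *Let $U$ be a smooth connected curve over $\mathbb F_p$. Let $\mathcal F$ be a lisse $\overline{\mathbb Q}_\ell$-sheaf on $U$ whose Frobenius eigenvalues at one closed point are algebraic.*

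*(i) The eigenvalues are algebraic at all closed points, and the number of unit roots is the same at all but finitely many of them.*

*(ii) Suppose that at every closed point $x$ the eigenvalues are algebraic integers and there is exactly one unit root $\lambda_x$. Then there is a continuous character $\pi_1(U)\to\mathbb F^\times$ sending each $\operatorname{Frob}_x$ to $\lambda_x \bmod\mathfrak p$.*

*Proof.* By [Lafforgue, Théorème VII.6], each irreducible constituent of $\mathcal F$ is a constant twist of a sheaf with algebraic eigenvalues. The hypothesis forces the twists to be algebraic. The rest of (i) follows from [DK, Theorem 1.3.3(i)].

By [Abe], there is an overconvergent $F$-isocrystal on $U$, with coefficients in a finite extension $E$ of $\mathbb Q_p$, having the same Frobenius polynomials as $\mathcal F$. In case (ii), the end of its slope-zero segment is the same vertex of the Newton polygon at every point. The slope-zero part is therefore a convergent subobject ([Katz1], [Kedlaya, Theorem 4.1]), of rank one for the $E$-structure. By [Crew, Theorem 2.1], it corresponds to a character $\pi_1(U)\to\mathcal O_E^\times$. Reduce this character modulo $\mathfrak p$. ∎

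The next lemma is a simple case of the trace formula of [Dwork]. Let $M$ be a lattice of rank $d$, with a norm on $M\otimes\mathbb R$ taking integer values on $M$. Let $F'/F$ be an extension of finite fields, and put $Q=\#F$. For $h\in F'[M]$, set
$$L(h,T)=\prod_u\bigl(1-\omega(N_{F'(u)/F}\,h(u))\,T^{[F'(u):F']}\bigr)^{-1},$$
where $u$ runs over the closed points of the torus $\operatorname{Spec}F'[M]$.

**Lemma 1.2.** *Suppose that all exponents occurring in $h$ have norm $<Q-1$. Let $h_0$ be the constant term of $h$. Then*
$$L(h,T)\equiv\bigl(1-N_{F'/F}(h_0)\,T\bigr)^{(-1)^{d+1}}\pmod{\mathfrak p}.$$

*Proof.* If $m_0,\dots,m_{n-1}\in M$ have norm $<Q-1$, then $\sum Q^jm_j$ has norm $<Q^n-1$. This sum vanishes only if all $m_j$ do, because nonzero elements of $QM$ have norm at least $Q$. Replacing $h$ by $h^{(\#F'-1)/(Q-1)}$, we may therefore assume $F'=F$.

Lift $h$ to $\tilde h\in W(F)[M]$ with the same exponents, and put $\tilde h_n(u)=\prod_{j<n}\tilde h(u^{Q^j})$. In the Euler factor at a point $u$ of degree $n$, replace the character value by the value of $\tilde h_n$ at the Teichmüller lift of $u$. This does not change the product modulo $p$.

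The new product is $\exp\sum S_nT^n/n$, where $S_n$ is the sum of $\tilde h_n$ over the $(Q^n-1)$-torsion points of the torus. By the first paragraph, $S_n=(Q^n-1)^d\,\tilde h_0^{\,n}$, where $\tilde h_0$ is the constant term of $\tilde h$. So the new product equals
$$\prod_{i=0}^d(1-Q^i\tilde h_0T)^{(-1)^{d-i+1}\binom di},$$
and the congruence follows. ∎

### 1.2. Two sheaves with pro-ℓ monodromy

We use the following criterion twice. Suppose that every polynomial $\det(1-T\operatorname{Frob})$ of a lisse sheaf is congruent to a power of $1-T$ modulo the maximal ideal of $\overline{\mathbb Z}_\ell$. By Chebotarev's theorem, the residual representation then has unipotent image. Hence the arithmetic monodromy group is pro-$\ell$.

**Proposition 1.3** (A Sheaf Whose Unit Root Disappears). *There are a finite field $F$, an open set $V\subset\mathbb A^1_F$, a point $b\in V(F)$ and a lisse sheaf $\mathcal K$ on $V$ with the following properties.*

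*(i) The monodromy group is pro-$\ell$, and all local monodromy groups are finite.*

*(ii) The Frobenius eigenvalues are algebraic integers. There is exactly one unit root at almost every closed point, and none at $b$.*

*Proof.* Put $N=\ell^2$. Choose a power $Q\equiv1\pmod N$ of $p$, and put $H=(Q-1)/N$. Let
$$R(u)=u\prod_{i=1}^{2N-2}(u-a_i),$$
and let $\Theta(a_1,\dots,a_{2N-2})$ be the coefficient of $u^{Q-1}$ in $R^H$.

The polynomial $\Theta$ is symmetric. When $N-1$ variables are set to zero, it becomes $\pm\prod a_i^H$, the product being over the others. Since $N-1\ge2$, it follows that $\Theta$ is nonconstant and is divisible by no $a_i$ and no $a_i-a_j$.

Choose an irreducible factor of $\Theta$ over $\mathbb F$ which involves $a_1$, and a general zero $(b,a_2,\dots,a_{2N-2})$ of that factor. Its coordinates are distinct and nonzero, and $\theta(t)=\Theta(t,a_2,\dots,a_{2N-2})$ is not the zero polynomial. Let $F\supset\mathbb F_Q$ be a finite field containing these coordinates, and put $V=\mathbb A^1_F\smallsetminus\{0,a_2,\dots,a_{2N-2}\}$.

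Consider the family over $V$ of smooth projective curves $v^N=R(u)$, with $a_1=t$. Each is branched at $2N$ points, including $\infty$, all with exponent $1$ modulo $N$. Let $\mathcal K$ be the eigensheaf in the first cohomology belonging to the faithful character of $\mu_N$ for which
$$\det(1-T\operatorname{Frob}_t\mid\mathcal K)=L(u^{1-Q}R^H,T).$$
Here norms are taken to $\mathbb F_Q$. The exponents of $u^{1-Q}R^H$ have absolute value at most $(N-1)H<Q-1$. By Lemma 1.2, the polynomial above is congruent to $1-N_{F(t)/\mathbb F_Q}(\theta(t))T$ modulo $\mathfrak p$. This proves (ii).

Modulo the maximal ideal above $\ell$, the same polynomial is congruent to the zeta function of $\mathbb P^1$ minus $2N$ rational points, hence to $(1-T)^{2N-2}$. So the monodromy group is pro-$\ell$.

When $t$ tends to another branch point, the curve has a semistable reduction consisting of two smooth irreducible components meeting in $\gcd(2,N)$ points. The group $\mu_N$ acts on the first cohomology of the dual graph through a quotient of order at most $2$. The logarithm of local monodromy takes values in that cohomology. Since $N>2$, it vanishes on $\mathcal K$. This proves (i). ∎

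**Lemma 1.4.** *Let $N>2p$ be a power of $\ell$, and let $Q=p^m$ be the cardinality of $\mathbb F_p(\mu_N)$. There are multiples $A_1,\dots,A_r$ of $(Q-1)/N$, with $r\ge2$ and $0<A_k<Q-1$, such that*
$$\sum_{i\ge0}(-1)^{ri}\binom{A_1}i\cdots\binom{A_r}i\,t^i=1+t^{Q/p}\quad\text{in }\mathbb F_p[t].$$

*Proof.* Let $I$ and $J$ be the sets of integers in the intervals $(0,N/p)$ and $(N/p,N)$. For $0<a<N$, write
$$A(a)=a(Q-1)/N=\sum_{j=0}^{m-1}d_j(a)\,p^{m-1-j}$$
in base $p$. Then $d_j(a)=\lfloor p\{p^ja/N\}\rfloor$. Thus $d_j(a)=0$ exactly when $p^ja \bmod N$ lies in $I$. In particular $d_0(a)\geq1$ for $a\in J$, with equality for the least element of $J$.

Let $0<j<m$. We claim that $d_j(a)=0$ for some $a\in J$. Let $e\in[2,N-1]$ represent $p^{-j}$ modulo $N$. It suffices to find $a'\in I$ with $ea'\in J$. If $e\in J$, take $a'=1$. Otherwise take the least $a'$ with $ea'>N/p$. Then
$$a'\le N/(2p)+1<N/p,\qquad ea'<N/p+e<N,$$
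which proves the claim.

Now list the numbers $A(a)$ for $a\in J$, each $p-1$ times. By Lucas's theorem, the product of binomial coefficients is $1$ for $i\in\{0,p^{m-1}\}$ and $0$ otherwise. Finally, $(-1)^r=1$ in $\mathbb F_p$. ∎

**Proposition 1.5** (A Sheaf Whose Unit Root Is a Kummer Character). *Let $N>2p$ be a power of $\ell$, let $F=\mathbb F_p(\mu_N)$, and put $Q=\#F$. There is a lisse sheaf $\mathcal H$ on $\mathbb A^1_F\smallsetminus\{0,1\}$ with pro-$\ell$ monodromy, whose Frobenius eigenvalues are algebraic integers, such that*
$$\det(1-T\operatorname{Frob}_{t,F'}\mid\mathcal H)\equiv1-N_{F'/F}(1+t)^{Q/p}\,T\pmod{\mathfrak p}$$
*for every finite extension $F'/F$ and every $t\in F'\smallsetminus\{0,1\}$.*

*Proof.* Take $A_1,\dots,A_r$ as in Lemma 1.4. The characters $\chi_k=\omega^{A_k}$ of $F^\times$ are nontrivial and have $\ell$-power order. Katz's hypergeometric sheaf attached to the disjoint lists $(1,\dots,1)$ and $(\chi_1,\dots,\chi_r)$ is lisse of rank $r$ outside $\{0,1,\infty\}$ [Katz2, §8.2 and Theorem 8.4.2]. After a constant twist by Gauss sums, we obtain a sheaf $\mathcal H$ whose trace at $t\in F'$ is
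$$(-1)^{r-1}\sum_{\substack{u_k\in F'\\u_1\cdots u_r=t}}\ \prod_k\chi_k\bigl(N_{F'/F}(1-u_k)\bigr).$$

Let $M=\mathbb Z^r/\mathbb Z(1,\dots,1)$, with norm $\max m_k-\min m_k$. Put
$$h=(1-tu_1)^{A_1}\prod_{k>1}(1-u_k)^{A_k}\in F'[M].$$
Then $\det(1-T\operatorname{Frob}_{t,F'}\mid\mathcal H)=L(h,T)^{(-1)^r}$, which gives integrality. The exponents of $h$ have norm $<Q-1$, and its constant term is $(1+t)^{Q/p}$ by Lemma 1.4. Lemma 1.2 gives the congruence.

Modulo the maximal ideal above $\ell$, the series $L(h,T)$ is congruent to the zeta function of the variety $\{u_1\cdots u_r=t,\ u_k\neq1\}$. By inclusion and exclusion, the number of points of this variety is an integer polynomial in the size of the field. That size is $1$ modulo $\ell$, so the zeta function is congruent to a power of $1-T$. Hence the monodromy group is pro-$\ell$. ∎

## §2. Local properties of homomorphisms between Galois groups

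From now on, $\tilde K_2$ is $\ell$-closed, and $\sigma$ respects constants and is nondegenerate. We also assume that there is a good place, since Theorem C is otherwise empty. We regard $\sigma$ as a homomorphism on $G_{K_1}$. A place of an algebraic extension of $K_1$ is called good or bad according to the place below it.

We need two facts from the local theory.

**Proposition 2.1** ([ST2, Propositions 1.5(i) and 2.2(i), (iv)]).

*(i) The decomposition groups of two distinct places of $\tilde K_2$ meet in a group of order prime to $\ell$.*

*(ii) At a bad place, $\sigma$ kills the $\ell$-Sylow subgroups of the inertia groups.*

Let $\tilde x$ be a good place of $K_1^{\rm sep}$. The image of its decomposition group has open image in $G_{k_2}$. By (i), it fixes a unique place $\tilde\phi(\tilde x)$ of $\tilde K_2$. We have $\tilde\phi(g\tilde x)=\sigma(g)\tilde\phi(\tilde x)$ for $g\in G_{K_1}$.

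**Definition 2.2** (Pairs). A *pair* $(K,L)$ consists of finite subextensions $K/K_1$ of $K_1^{\rm sep}$ and $L/K_2$ of $\tilde K_2$, both containing $\mu_\ell$, such that $\sigma(G_K)$ fixes $L$.

Every such $L$ belongs to a pair. For a pair, $\tilde\phi$ induces a map $\phi$ from the good places of $K$ to the places of $L$. Since $\tilde K_2$ is $\ell$-closed, every representation $\rho$ of $G_L$ with pro-$\ell$ image factors through $\operatorname{Gal}(\tilde K_2/L)$. It therefore has a pull-back $\rho\sigma$ to $G_K$.

Identify $G_{\mathbb F_p}$ with $\hat{\mathbb Z}$. The open map $G_{k_1}\to G_{k_2}$ is multiplication by a unit $\beta$ of $\hat{\mathbb Z}\otimes\mathbb Q$. Fix an integer $c\ge1$ with $c\beta^{-1}\in\hat{\mathbb Z}$.

Let $x$ be a good place of $K$ and put $y=\phi(x)$. Taking degrees over $\mathbb F_p$, we see that $\sigma$ maps inertia at $x$ into inertia at $y$, and that
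$$\sigma(\operatorname{Frob}_x)\equiv\operatorname{Frob}_y^{\,\beta\deg x/\deg y}\tag{2.1}$$
modulo inertia. The exponent lies in $\hat{\mathbb Z}$. Hence
$$w(x)\overset{\rm def}=c\deg x/\deg y$$
is a positive integer.

**Lemma 2.3.** *The image of $\phi$ is infinite, and the $\ell$-component $\beta_\ell$ of $\beta$ equals $1$.*

*Proof.* It suffices to treat one pair. If $\tilde\phi$ were constant, equivariance would make $\sigma$ degenerate. So we can choose a pair with good places $x_1,x_2$ whose images $y_1,y_2$ are distinct.

For each good $x$, the map $\sigma$ induces a map between the quotients $\mathbb Z_\ell(1)$ of the inertia groups at $x$ and $\phi(x)$. Let $\Lambda$ be the set of all $\phi(x)$ for which this map is nonzero.

Suppose that $\Lambda$ is finite. The Grunwald–Wang theorem has no exceptional case for function fields [AT, Chapter X]. So for each $n$ there is a character $\chi:G_L\to\mathbb Z/\ell^n$, unramified on $\Lambda\cup\{y_1,y_2\}$, with
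$$\chi(\operatorname{Frob}_{y_1})=1,\qquad\chi(\operatorname{Frob}_{y_2})=0 .$$
By Proposition 2.1(ii) and the definition of $\Lambda$, the character $\chi\sigma$ is everywhere unramified. It therefore kills the principal divisor $h\cdot((\deg x_2)x_1-(\deg x_1)x_2)$, where $h$ is the class number of $K$. By (2.1),
$$h\,\beta_\ell\deg x_1\deg x_2/\deg y_1\equiv0\pmod{\ell^n}.$$
This is false for large $n$. Hence $\Lambda$ is infinite.

In particular, some map $\mathbb Z_\ell(1)\to\mathbb Z_\ell(1)$ as above is nonzero. It is equivariant for conjugation by Frobenius, so $p^{\deg x}=p^{\beta\deg x}$ in $\mathbb Z_\ell^\times$. Taking logarithms gives $\beta_\ell=1$. ∎

We record two consequences. First, let $\rho$ be a representation of $G_L$ with pro-$\ell$ image, unramified at $y=\phi(x)$. Then $\rho\sigma$ is unramified at $x$, and up to conjugacy
$$\rho\sigma(\operatorname{Frob}_x)^c=\rho(\operatorname{Frob}_y)^{w(x)}.\tag{2.2}$$

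Second, put
$$\kappa\overset{\rm def}=\mathbb F_p(\mu_{\ell^\infty}).$$
The group $\operatorname{Gal}(\kappa/\mathbb F_p(\mu_\ell))$ is pro-$\ell$, so $g$ and $\sigma(g)$ act in the same way on $\kappa$ for every $g\in G_K$. Thus $(KF,LF)$ is again a pair for each finite field $F\subset\kappa$.

*Proof of Theorem C.* Take $F,b,\mathcal K$ from Proposition 1.3. Choose a nonconstant $f_0\in K_2$ vanishing at $y$, and put $f=b+f_0$. Let $\rho$ be the representation of $G_{K_2F}$ defined by $f^*\mathcal K$.

Choose a pair $(K,L)$ with $L\supset K_2F$ and $\rho(G_L)$ torsion-free. The local monodromy groups are finite, so $\rho$ is unramified at every place of $L$. Then $\rho\sigma$ is unramified at the good places of $K$. By Proposition 2.1(ii), it is also unramified at the bad ones. It thus defines a lisse sheaf on the complete curve of $K$.

By (2.2) and Lemma 2.3, this sheaf has algebraic eigenvalues and exactly one unit root at infinitely many places. By Theorem 1.1(i), it has exactly one unit root at almost every place. But it has none at a good place $x$ with $\phi(x)$ above $y$, because there $f(\phi(x))=b$. So there are only finitely many such $x$. ∎

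## §3. Recovering tame characters

From now on we assume, in addition, that $\sigma$ is point-theoretic.

**Proposition 3.1** (Reciprocity). *Let $F=\mathbb F_p(\mu_N)$, where $N>2p$ is a power of $\ell$. Let $(K,L)$ be a pair of fields containing $F$, and let $f\in L$ be nonconstant. Let $B$ be a finite set of places of $K$ containing the bad places and all good $x$ with $f(\phi(x))\in\{0,\infty\}$. Then*
$$\prod_{x\notin B}N_{k(\phi(x))/F}\bigl(f(\phi(x))\bigr)^{w(x)\operatorname{ord}_x(g)}=1$$
*for every $g\in K^\times$ which takes the value $1$ at all places of $B$.*

Such sets $B$ exist by Theorem C.

*Proof.* Put $Q=\#F$, and let $a\in F^\times$. Let $\rho$ be the representation of $G_L$ obtained by pulling back the sheaf $\mathcal H$ of Proposition 1.5 along $f/a-1$. Remove from the curve of $K$ the set $B$ and the places with $f(\phi(x))\in\{a,2a\}$. By Theorem C, what remains is an open set $U_a$.

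By (2.2), $\rho\sigma$ is lisse on $U_a$. At each $x\in U_a$ its eigenvalues are algebraic integers, and there is exactly one unit root $\lambda_x$. With $y=\phi(x)$, we have
$$\lambda_x^{\,c}\equiv N_{k(y)/F}\bigl(f(y)/a\bigr)^{w(x)Q/p}\pmod{\mathfrak p}.$$

Take the character given by Theorem 1.1(ii) and raise it to the power $cp$. Multiply it by the everywhere unramified character $\operatorname{Frob}_x\mapsto a^{c[k(x):F]}$. Since $w(x)[k(y):F]=c[k(x):F]$, the result is a character $\epsilon:G_K\to F^\times$, unramified on $U_a$, with
$$\epsilon(\operatorname{Frob}_x)=N_{k(y)/F}(f(y))^{w(x)}\qquad(x\in U_a).$$

By Chebotarev's theorem, $\epsilon$ does not depend on $a$. Since $\#F^\times>3$, the sets $U_a$ cover the complement of $B$. Thus $\epsilon$ is unramified outside $B$, and the last formula holds there. Its order is prime to $p$, so it is at most tamely ramified on $B$. The assertion is now Artin's reciprocity law for $\epsilon$. ∎

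## §4. Recovering rational functions

### 4.1. Norm polynomials

Fix a pair $(K,L)$ and a nonconstant $t\in L$. Let $X$ be the smooth projective curve over $\kappa$ with function field $K\kappa$. It need not be geometrically connected. In this section all degrees are taken over $\kappa$. Every finite extension of $\kappa$ has degree prime to $\ell$, so $\kappa^\times$ is $\ell$-divisible.

Let $x$ be a good closed point of $X$, and let $\tilde x$ lie above it. The value $t(\tilde\phi(\tilde x))$ is well defined up to conjugacy over $\kappa$. It defines a closed point $\pi(x)$ of $\mathbb P^1_\kappa$. By Theorem C, the map $\pi$ has finite fibers.

Fix a nonempty finite set $B\subset X$ containing the bad points and $\pi^{-1}\{0,\infty\}$. Put $X_z=\pi^{-1}(z)$, and let $\kappa^\circ$ be the cofinite set of $z\in\kappa^\times$ with $X_z\cap B=\emptyset$. We regard $B$ and $X_z$ as reduced divisors.

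For $x\notin B$, let $P_x\in\kappa[Z]$ be the power of the monic minimal polynomial of $\pi(x)$ which has degree $c\deg x$. Such a power exists. Indeed, for a large finite field $F\subset\kappa$, regard $x$ and $y=\phi(x)$ as places of $KF$ and $LF$. Then
$$P_x(Z)=N_{k(y)/F}\bigl(Z-t(y)\bigr)^{w(x)}.$$
By multiplicativity, we define $P_A\in\kappa(Z)^\times$ for every divisor $A$ disjoint from $B$.

**Lemma 4.1.** *Let $z\in\kappa^\circ$. There are unique homomorphisms $\epsilon_x:\kappa(x)^\times\to\kappa^\times$, for $x\in X_z$, with the following property. If we put $\epsilon_x(0)=0$, then*
$$P_{\operatorname{div}g}(z)=\prod_{x\in X_z}\epsilon_x(g(x))$$
*for every $g\in K\kappa$ which equals $1$ on $B$ and is regular on $X_z$.*

*Proof.* If $g$ vanishes at a point of $X_z$, both sides are zero. The remaining functions $g$ form a group, on which $g\mapsto P_{\operatorname{div}g}(z)$ is a homomorphism. By weak approximation, this group surjects onto $\prod_{x\in X_z}\kappa(x)^\times$.

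If $g=1$ on $X_z$, then $P_{\operatorname{div}g}(z)=1$. This is Proposition 3.1 for $f=z-t$ and the pair $(KF,LF)$, with $F$ sufficiently large. So the homomorphism factors through $\prod\kappa(x)^\times$. ∎

Let $D$ be an effective divisor disjoint from $B$. Consider the affine space over $\kappa$
$$\mathcal A_D=1+H^0(X,\mathcal O(D-B)).$$
For $g\in\mathcal A_D$, put $P_g=P_{D+\operatorname{div}g}$. This is a monic polynomial of degree $c\deg D$. If $z\in\kappa^\circ$ and $X_z$ is disjoint from $D$, then
$$P_g(z)=P_D(z)\prod_{x\in X_z}\epsilon_x(g(x)),\qquad P_D(z)\ne0 .\tag{4.1}$$

### 4.2. The local characters

The next proof uses the finite difference argument familiar from the Skitovich–Darmois theorem. Its last step is a special case of a known description of multiplicative polynomial functions (see [DTV]).

**Lemma 4.2.** *Let $S\subset\kappa^\circ$ be finite, with $\deg X_z\le d$ for all $z\in S$. Suppose that there is an effective divisor $D$, disjoint from $B\cup\pi^{-1}(S)$, such that*
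$$\deg D>\deg\Omega^1_X(B)+2d,\qquad \#S\ge c\deg D+2 .$$
*Then, for each $x\in\pi^{-1}(S)$, the map $\epsilon_x$ is a nonempty finite product of field embeddings $\kappa(x)\to\mathbb F$.*

*Proof.* Put $n=c\deg D$. Choose distinct $z_0=\pi(x),z_1,\dots,z_{n+1}$ in $S$. There are nonzero constants $a_i$ with $\sum a_iP(z_i)=0$ for every polynomial $P$ of degree at most $n$.

Let $b,b_1,\dots,b_{n+1}\in\kappa(x)$. By the bound on $\deg D$, the groups $H^1(\mathcal O(D-B-X_{z_0}-X_{z_i}))$ vanish. So we can choose:

- $g\in\mathcal A_D$, equal to $b$ at $x$ and to $1$ on the rest of $X_{z_0}$;
- for $1\le i\le n+1$, a section $v_i\in H^0(\mathcal O(D-B-X_{z_i}))$, equal to $b_i$ at $x$ and to $0$ on the rest of $X_{z_0}$.

For $J\subset\{1,\dots,n+1\}$, put $g_J=g+\sum_{i\in J}v_i$. Add the relations $\sum_ia_iP_{g_J}(z_i)=0$ with signs $(-1)^{\#J}$. For $i\geq1$, formula (4.1) shows that $P_{g_J}(z_i)$ does not depend on whether $i\in J$. These terms cancel, and we are left with
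$$\sum_J(-1)^{\#J}\,\epsilon_x\Bigl(b+\sum_{i\in J}b_i\Bigr)=0 .$$

Thus all $(n+1)$-fold differences of $\epsilon_x$ vanish. On a finite subfield $F'\subset\kappa(x)$, the map $\epsilon_x$ is therefore a polynomial of degree at most $n$ in the $\mathbb F_p$-coordinates. So it is an $\mathbb F$-linear combination of products of at most $n$ embeddings $F'\to\mathbb F$.

Both $\epsilon_x$ and these products are characters of the multiplicative monoid of $F'$. By Dedekind's independence theorem, $\epsilon_x|_{F'}$ is one of the products. The product is nonempty because $\epsilon_x(0)=0$. The bound $n$ does not depend on $F'$, so the assertion follows by compactness. ∎

The fibers of $\pi$ might grow too fast for the hypothesis of Lemma 4.2 to hold on $X$. A Kummer cover supplies many fibers of the same size.

**Proposition 4.3.** *For every $x\in\pi^{-1}(\kappa^\circ)$, the map $\epsilon_x$ is a nonempty finite product of field embeddings $\kappa(x)\to\mathbb F$.*

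*Proof.* Put $C=\max(1,\deg\Omega_X^1(B))$. Choose $S\subset\kappa^\circ$ containing $z=\pi(x)$, with $\#S=2cC+1$. Let $d$ bound the degrees of the fibers over $S$. Fix a closed point $x_*\notin B\cup\pi^{-1}(S)$.

Let $m$ be a large power of $\ell$, and choose $t'\in\tilde K_2$ with $t'^m=t$. Put $L'=L(\mu_m,t')$. Let $K'$ correspond to $G_K\cap\sigma^{-1}(\operatorname{Gal}(\tilde K_2/L'))$. We use primes for the objects attached to $(K',L')$ and $t'$, and we take $B'$ to be the inverse image of $B$.

The cover $X'\to X$ is cyclic, and $g\mapsto\zeta_g=\sigma(g)t'/t'$ embeds its group in $\mu_m$. It is tame, and it is étale outside $B$. Hence
$$\deg\Omega^1_{X'}(B')\le mC .$$
Its residue field extensions are trivial, since their degrees are both powers of $\ell$ and prime to $\ell$.

Let $S'\subset\kappa$ be the set of all $m$-th roots of elements of $S$, so that $\#S'=m(2cC+1)$. If $\pi'(x')\in S'$, then $\pi'(gx')=\zeta_g^{-1}\pi'(x')$. Therefore $X'_{z'}$ maps injectively to $X_{z'^m}$ for each $z'\in S'$, and has degree at most $d$.

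For large $m$, some multiple $D$ of a point above $x_*$ satisfies
$$mC+2d<\deg D\le2mC .$$
Then $c\deg D+2\le\#S'$, so Lemma 4.2 applies on $X'$. It proves the assertion for $\epsilon'_{x'}$, where $x'$ is any point above $x$.

It remains to show $\epsilon_x=\epsilon'_{x'}$. For a point of $X'\smallsetminus B'$, the polynomial attached to its image in $X$ has as roots the $m$-th powers of the roots of its own polynomial. Hence, if $g\in K'\kappa$ equals $1$ on $B'$ and is a unit above $X_z$, then
$$P_{\operatorname{div}N(g)}(z)=\prod_{z'^m=z}P'_{\operatorname{div}g}(z').$$
Here $N$ is the norm to $K\kappa$, and the signs cancel because $\operatorname{div}g$ has degree zero. Choose $g$ equal to a given $b\in\kappa(x)^\times$ at $x'$, and to $1$ at the other points above $X_z$. By Lemma 4.1, the identity reads $\epsilon_x(b)=\epsilon'_{x'}(b)$. ∎

### 4.3. Matching functions

**Definition 4.4** (Matching). Let $t\in\tilde K_2$ and $u\in\overline K_1$ be nonconstant. We say that $u$ *matches* $t$ if $u(\tilde x)$ and $t(\tilde\phi(\tilde x))$ are conjugate over $\mathbb F_p$ for all places $\tilde x$ of $\overline K_1$, except those above a finite set of places of $K_1$.

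**Proposition 4.5.** *Every nonconstant $t\in\tilde K_2$ is matched by some $u\in\overline K_1$.*

*Proof.* Choose a pair with $t\in L$, and keep the notation of 4.1. Fix a closed point $x_*\notin B$, and put $U=X\smallsetminus(B\cup\{x_*\})$. In this proof $D$ runs over the sufficiently large multiples of $x_*$. For $\xi\in U(\mathbb F)$, the function $g\mapsto g(\xi)$ on $\mathcal A_D$ is then affine and nonconstant. Distinct points $\xi$ define distinct hyperplanes over $\mathbb F$.

*Step 1: a ring of functions.* Choose representatives $\alpha$ for $\operatorname{Aut}(\kappa)$ modulo the integer powers of the $p$-th power map. Extend each to an automorphism of $\mathbb F$. Let $g_1,\dots,g_s$ be affine coordinates on $\mathcal A_D\simeq\kappa^s$, and put $Y_{\alpha,i}=\alpha(g_i)$.

The functions $Y_{\alpha,i}$ are algebraically independent over $\mathbb F$. Otherwise, by Artin's theorem [Lang, VI, §12], they would satisfy a nonzero additive polynomial. Restricting to a suitable coordinate axis would give a linear relation among distinct automorphisms of $\kappa$, which is impossible. So the perfect polynomial ring
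$$\mathcal R_D=\mathbb F\bigl[Y_{\alpha,i}^{1/p^\infty}\bigr]$$
is a ring of functions on $\mathcal A_D$. It contains $\lambda_{\alpha,\xi}(g)=\alpha(g(\xi))$, which is a nonconstant affine form in $Y_{\alpha,1},\dots,Y_{\alpha,s}$.

Let $z\in\kappa^\circ$ with $z\neq\pi(x_*)$. By (4.1) and Proposition 4.3,
$$P_g(z)=P_D(z)\prod_{(\alpha,\xi,j)\in\mathcal L_z}\lambda_{\alpha,\xi}(g)^{p^j}.\tag{4.2}$$
Here $\mathcal L_z$ is a finite list, independent of $D$, of triples with $j\in\mathbb Z$ and $\xi$ above $X_z$. By Lagrange interpolation, $g\mapsto P_g(Z)$ is given by a monic polynomial $\Phi_D\in\mathcal R_D[Z]$.

One such $\Phi_D$ involves only finitely many variables, so only finitely many $\alpha$ occur in all the lists together. Infinitely many lists are nonempty. Otherwise $P_g=P_D$ for all $D$ and $g$, which would make $\pi$ constant on $U$.

Consequently there are a single $\alpha$ and infinitely many pairs $(z_n,\xi_n)$ such that $(\alpha,\xi_n,j_n)\in\mathcal L_{z_n}$ for some $j_n$. We may take the $z_n$ distinct, and then the $\xi_n$ are distinct too.

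*Step 2: a correspondence.* Let $R_D$ be the set of $(v,\xi)\in\mathbb A^1(\mathbb F)\times U(\mathbb F)$ such that $\Phi_D(\alpha v)$ vanishes identically on the hyperplane $\lambda_{\alpha,\xi}=0$ in the space of the variables $Y$.

This set is Zariski closed. To see it, raise $\Phi_D$ to a power of $p$ to remove fractional exponents, and apply $\alpha^{-1}$ to all coefficients. The coefficients of the polynomial and of the affine form then become regular functions of $v$ and $\xi$. Locally on $U$, one can solve the equation of the hyperplane for one variable.

For all but finitely many $v$ we have $\Phi_D(\alpha v)\ne0$, so the fiber of $R_D$ over $v$ is finite. Thus $\dim R_D\le1$. By (4.2), every $R_D$ contains all the points $(\alpha^{-1}z_n,\xi_n)$. Let $R$ be a one-dimensional irreducible component of their closure. Then $R\subset R_D$ for every $D$, and both projections of $R$ are nonconstant.

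*Step 3: the values.* Let $(v,\xi)\in R$. Let $x\in U$ and $z\in\mathbb A^1_\kappa$ be the closed points below $\xi$ and $\alpha v$. We claim that $z=\pi(x)$.

Suppose not. For $D$ large, the Riemann–Roch theorem gives $g\in\mathcal A_D$ vanishing at $x$ such that $D+\operatorname{div}g$ avoids the finite set $\pi^{-1}(z)$. Then $P_g(\alpha v)\ne0$. But $\lambda_{\alpha,\xi}(g)=0$ and $(v,\xi)\in R_D$, so $P_g(\alpha v)=0$. This contradiction proves the claim.

Embed the function field of $R$ into $\overline K_1$ over $K\kappa$, and let $u$ be the image of the coordinate $v$. Outside the places above a finite set of places of $K_1$, every place of $\overline K_1$ has a center on $R$. By the claim, $u$ matches $t$. ∎

## §5. Recovering the field embedding

Call a set of places of a global function field *thick* if the number of its members of degree at most $n$ over $\mathbb F_p$ is not $O(p^{n/2})$. Cofinite sets are thick. If a finite union is thick, so is one of its parts.

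**Lemma 5.1.** *Let $K'/K$ be a finite extension of global function fields, and let $u\in K$ and $u'\in K'$ be nonconstant. Suppose that each $x$ in a thick set has an extension $x'$ to $K'$ such that $u'(x')$ and $u(x)$ are conjugate over $\mathbb F_p$. Then $u'=u^{p^j}$ for some $j\in\mathbb Z$.*

*Proof.* Discard the poles. If $\deg x\le n$, then $x'$ is a zero of $u'-u^{p^j}$ or of $u-u'^{p^j}$ for some $0\le j\le n/2$. If none of these functions were zero, each would have $O(p^j)$ zeros. There would then be only $O(p^{n/2})$ such places $x$. ∎

So the function matching $t$ is unique up to replacing $u$ by $u^{p^j}$. If $u$ matches $t$ and $g\in G_{K_1}$, then $gu$ matches $\sigma(g)t$. If $\sigma(g)t=t$, it follows that $gu=u^{p^j}$, and $j=0$ because the orbit of $u$ is finite.

Therefore, for a pair $(K,L)$, each nonconstant $t\in L$ is matched by some $u_t\in K$. The same holds with $K_1,K_2$ in place of $K,L$. Fix a separating element $t_0\in K_2$. Let $u_0\in K_1$ be the unique function which matches $t_0$ and is not a $p$-th power in $K_1$.

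**Proposition 5.2.** *For each pair $(K,L)$, there is a unique embedding $\gamma:L\to\overline K_1$ such that $\gamma(t_0)=u_0$ and $\gamma(t)$ matches $t$ for all nonconstant $t\in L$.*

*Proof.* Identify $\mathbb F_p(t_0)$ with $\mathbb F_p(u_0)$. For almost every place $x$ of $K$, the places $x$ and $\phi(x)$ agree on this common subfield. So they have a common extension to one of the finitely many field factors $M$ of $K\otimes_{\mathbb F_p(t_0)}L$. A single factor $M$ serves for a thick set of $x$.

By Lemma 5.1, each nonconstant $t\in L$ equals some $u_t^{p^j}$ in $M$. A $K$-embedding of $M$ into $\overline K_1$ thus restricts to an embedding $\gamma$ as required.

Let $\gamma'$ be another one, and let $K'$ be a global field containing both images. Since $\gamma(t_0)=\gamma'(t_0)$, we have $[K':\gamma L]=[K':\gamma'L]$. Hence
$$[K':\mathbb F_p(\gamma t)]=[K':\mathbb F_p(\gamma't)]$$
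for every nonconstant $t$. As $\gamma'(t)=\gamma(t)^{p^j}$, this forces $j=0$. Nonconstant elements generate $L$, so $\gamma'=\gamma$. ∎

*Proof of Theorem A.* Suppose that $\sigma$ is nondegenerate. The embeddings of Proposition 5.2 are compatible, and define $\tilde\gamma:\tilde K_2\to\overline K_1$.

For $g\in G_{K_1}$, the embedding $g\circ\tilde\gamma\circ\sigma(g)^{-1}$ has the same two defining properties. It therefore equals $\tilde\gamma$, which is the required equivariance.

The image of $\tilde\gamma$ is separable over $\mathbb F_p(u_0)$, so it lies in $K_1^{\rm sep}$. By equivariance it lies in $\tilde K_1$, and $\tilde\gamma(K_2)\subset K_1$. The extension $K_1/\tilde\gamma(K_2)$ is separable because $K_1/\mathbb F_p(u_0)$ is.

Let $\tilde\gamma'$ be any embedding as in the theorem. The pull-back along $\tilde\gamma'$ of a place $\tilde x$ is fixed by the image of the decomposition group of $\tilde x$. So it equals $\tilde\phi(\tilde x)$. Hence $\tilde\gamma'(t)$ matches $t$ for every nonconstant $t$. Separability gives $\tilde\gamma'(t_0)=u_0$, and Proposition 5.2 gives $\tilde\gamma'=\tilde\gamma$. ∎

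*Proof of Theorem B.* A separable embedding $K_2\to K_1$ extends to $\tilde K_2\to\tilde K_1$. It induces an open homomorphism, well defined up to conjugacy, for which every place is good and no inertia group is killed.

Conversely, let $\sigma$ be open. Then $\sigma$ is nondegenerate. By class field theory, every $\mathbb Z_r$-extension of $K_1$ with $r\neq p$ is constant, and $\overline{\mathfrak G}_1$ has order prime to $p$. So $\sigma$ respects constants. The field $\tilde K_2$ is $\ell$-closed for every $\ell\in\Sigma$. The existence statement of Theorem A now gives surjectivity, and the uniqueness statement gives injectivity.

Finally, suppose that $\sigma$ does not kill an inertia group at $x$. Then it does not kill its $\ell$-Sylow subgroup for some $\ell\in\Sigma$. By Proposition 2.1(ii), $x$ is good. This proves the last assertion. ∎

**Corollary 5.3.** *In the profinite or the prime-to-characteristic case, let $\sigma:\mathfrak G_1\to\mathfrak G_2$ be a nondegenerate continuous homomorphism which maps each decomposition group onto an open subgroup of a decomposition group. Then $\sigma$ is induced by a unique separable embedding $K_2\to K_1$. In particular, it is open, proper and inertia-rigid.*

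*Proof.* By [ST2, Proposition 2.1(v)], $\sigma$ maps inertia groups into inertia groups. By [ST2, Lemma 2.3], it then maps $\overline{\mathfrak G}_1$ into $\overline{\mathfrak G}_2$. The induced map $G_{k_1}\to G_{k_2}$ is open, since the image of a single decomposition group is already open in $G_{k_2}$. So Theorem A applies. The last assertion is [ST2, Theorem 4.8(i)]. ∎

**Remark 5.4.** The degenerate alternative in Theorem A does occur. If $k_1=k_2$ and $K_2$ has a rational place, compose the projection $\mathfrak G_1\to G_{k_1}$ with a splitting of a decomposition group at that place.
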